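# Multiphase thresholding converges to mean curvature flow with triple junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the multiphase thresholding scheme of Merriman–Bence–Osher and Esedoğlu–Otto converges to mean curvature flow with triple junctions, in every dimension, for as long as the flow is regular. The energies converge as well. The same holds for the volume-preserving scheme. Previous convergence theorems for these schemes assumed convergence of the energies. The proof uses a discrete two-point function for partitions.

## 1. Introduction

### The schemes

We work on the torus $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\ge2$, with $P\ge2$ phases. A *partition* is a measurable map $\chi:\mathbb T\to\{e_1,\dots,e_P\}\subset\mathbb R^P$. The surface tensions form a symmetric matrix $\sigma$ with $\sigma_{ii}=0$ and $\sigma_{ij}>0$ for $i\neq j$. We always assume:

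**(A)** $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$, and $\sigma$ is negative definite on $\{v:\sum v_i=0\}$.

The main theorem uses the admissibility condition of [FHLS]:

**(S)** $\sigma_{ij}=|\mathsf v_i-\mathsf v_j|$ for affinely independent points $\mathsf v_1,\dots,\mathsf v_P$ of a Euclidean space.

This includes equal tensions, and all three-phase tensions satisfying the strict triangle inequality. It implies (A), because $|v|=c\int_0^\infty(1-e^{-s|v|^2})s^{-3/2}ds$ and Gaussians are strictly positive definite.

Let $h>0$ be the time step and $\varepsilon=\sqrt{2h}$. Let $G$ be the standard Gaussian density and $G_r=r^{-d}G(\cdot/r)$. *Thresholding* [MBO, EO] is the iteration
$$u^n=G_\varepsilon*\chi^n,\qquad \chi^{n+1}(x)=e_k\ \text{ for some }k\in\operatorname*{argmin}_l\,(\sigma u^n(x)+b^n)_l .$$
In the *free* scheme, $b^n=0$ and ties are broken in any measurable way. In the *volume-preserving* scheme [RW, JME], the vector $b^n\in\mathbb R^P$ and the tie-breaking are chosen so that $\int\chi^{n+1}=\int\chi^n$. We normalize $\sum_k b^n_k=0$ and write $\chi_h(t)=\chi^{\lfloor t/h\rfloor}$.

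For a partition of finite perimeter, let $I_{ij}$ be the common reduced boundary of phases $i<j$, and let $\mathbf n$ be its normal from $i$ to $j$. With $\kappa=\sqrt{\pi/2}$, set
$$\mu=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}|_{I_{ij}},\qquad E(\chi)=\mu(\mathbb T),\qquad E_h(\chi)=\frac\kappa\varepsilon\int\chi\cdot\sigma\,G_\varepsilon*\chi .$$
The triangle inequality along lines gives $E_h\le E$; see [EO].

### Previous results

For the free scheme with two phases, Evans [Ev] and Barles–Georgelin [BG] proved convergence using the comparison principle. In that setting, convergence of the energies is known for smooth flows [SY] and mean convex flows [FL].

With three or more phases, or with a volume constraint, there is no comparison principle. Laux and Otto [LO] proved convergence of the multiphase scheme to a distributional solution **under the assumption**
$$\int_0^TE_h(\chi_h(t))\,dt\longrightarrow\int_0^TE(\chi(t))\,dt,\tag{1}$$
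where $\chi$ is the limit of $\chi_h$. The results of Laux–Lelmi [LL] for general mobilities and of Laux–Swartz [LS] for the volume-preserving scheme make the same assumption. See [KL] for a recent account of what is known about (1).

Weak–strong uniqueness is known for planar networks [FHLS], double bubbles in $\mathbb R^3$ [HL1] and two-phase volume-preserving flow [La]. Applying these results to thresholding has required (1). Unconditional convergence is known for other approximations: certain vectorial Allen–Cahn systems [FM, LT] and two-phase minimizing movements [JN, DS]. To my knowledge, no unconditional convergence theorem was known for thresholding with moving triple junctions, even in the plane with equal tensions, or for volume-preserving thresholding.

### New results

A family of partitions $\bar\chi(t)$, $0\le t\le T$, with open phases $\bar\Omega_i(t)$, is a *regular flow* if the following hold.

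1. Near each point, $\bar\chi(0)$ is diffeomorphic to a single phase, to two phases separated by a hyperplane, or to three distinct phases separated by $Y\times\mathbb R^{d-2}$. Here $Y\subset\mathbb R^2$ consists of three rays at $120^\circ$.
2. $\bar\Omega_i(t)=\Psi_t(\bar\Omega_i(0))$ for a smooth isotopy $(\Psi_t)_{t\in[0,T]}$ of $\mathbb T$.
3. Let $\bar I_{ij}=\partial\bar\Omega_i\cap\partial\bar\Omega_j$ have normal $\bar{\mathbf n}_{ij}$ from $i$ to $j$, normal velocity $V_{ij}$ and mean curvature $H_{ij}=\operatorname{div}\bar{\mathbf n}_{ij}$. Then
$$\sigma_{ij}(V_{ij}+H_{ij})=\alpha_i(t)-\alpha_j(t)\quad\text{on }\bar I_{ij},$$
and Herring's condition $\sigma_{ij}\bar{\mathbf n}_{ij}+\sigma_{jk}\bar{\mathbf n}_{jk}+\sigma_{ki}\bar{\mathbf n}_{ki}=0$ holds on the triple junctions.

In the free case $\alpha=0$. In the volume-preserving case $\alpha$ is smooth and every phase has constant positive volume.

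**Theorem 1.** *Assume (S), and let $\bar\chi$ be a free or volume-preserving regular flow on $[0,T]$. Run the corresponding scheme from data with $\chi_h(0)\to\bar\chi(0)$ in $L^1$ and $\limsup E_h(\chi_h(0))\le E(\bar\chi(0))$, for instance from $\bar\chi(0)$ itself. Then*
$$\lim_{h\to0}\ \sup_{0\le t\le T}\Big(\|\chi_h(t)-\bar\chi(t)\|_{L^1}+\big|E_h(\chi_h(t))-E(\bar\chi(t))\big|\Big)=0 .$$
*In particular, (1) holds.*

The main step is an inequality valid for all data of bounded energy and all times. Its point is that a failure of (1) enters only *linearly*.

**Theorem 2.** *Assume (A), $T<\infty$ and $E_h(\chi_h(0))\le E_0$. In the volume-preserving case, assume that the volumes of the phases are bounded away from zero. Every sequence $h\to0$ has a subsequence along which $\chi_h(t)\to\chi(t)$ in $L^1$ uniformly on $[0,T]$, and $E_h(\chi_h(t))\to E_*(t)$ for every $t$. The defect $\lambda(t)=E_*(t)-E(\chi(t))$ is nonnegative.*

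*Moreover, there is $\Lambda\in L^2(0,T;\mathbb R^P)$, zero in the free case, such that for all smooth $B:\mathbb T\times[0,T]\to\mathbb R^d$ and $\phi:\mathbb T\times[0,T]\to\mathbb R^P$ and all $\tau\le T$,*
$$\begin{aligned}\Big[E_*-\int\chi\cdot\phi\Big]_0^\tau\le\int_0^\tau\Big\{&\int\big(\operatorname{div}B-\mathbf n\cdot\nabla B\,\mathbf n+Cg^2\big)\,d\mu+C\lambda\\&-L(\chi,t)+\Lambda\cdot\int\chi\operatorname{div}B\Big\}\,dt .\end{aligned}\tag{2}$$
*Here*
$$g=\sigma_{ij}B\cdot\mathbf n+\phi_i-\phi_j\ \text{ on }I_{ij},\qquad L(\chi,t)=\sum_i\int\chi_i\big(\partial_t\phi_i+\operatorname{div}(\phi_iB)\big),$$
*and $C$ depends only on $d$, $\sigma$ and a bound for $|B|+|\nabla B|+|\phi|$.*

We obtain no rate of convergence, and Theorem 1 does not cover junctions of four or more phases.

### Method and credit

Julin and Niinikoski [JN] prove consistency of a scheme with no comparison principle by doubling the variables at the discrete level. Huisken's two-point function $(x-y)\cdot\nu(x)/|x-y|^2$ controls the regularity of the next iterate. That regularity yields a one-step inequality, uniform in $h$, which can be iterated.

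Our argument has a similar outline. The supremum of their function is infinite at a triple junction. We use an averaged two-point function built from the sign of $(y-x)\cdot\nu$. Where its average is small, the next interface is a nondegenerate level set with normal close to $\nu$. Its total mass is asymptotically the energy defect (§3). This gives the one-step inequality of §4, in which the remaining region is absorbed by a correction of size $O(\sqrt h)$ to the energy.

The variational structure and compactness in §2 are from [EO, LO], and the multiplier bound follows the idea of [LS]. The sign function is the nonlocal calibration of a half-space [Ca, Pa]. Comparison with the transported previous iterate is also used in [DS]. The calibrations and the stability computation in §6 are due to [FHLS], with variants in [HL2, La]. In §7 we extend the constructions of [FHLS, HL1] to regular flows in all dimensions.

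## 2. Preliminaries

In §§2–5, the constants $c,C>0$ depend only on the quantities listed in Theorem 2. Constants in $O(\cdot)$ may also depend on $E_0$ and on higher derivatives of the test functions. The step $h$ is always small, and $(\nabla B)_{kl}=\partial_lB_k$.

For a partition $\chi$, put $u=G_\varepsilon*\chi$ and
$$m(x,z)=\varepsilon^{-1}\chi(x)\cdot\sigma\chi(x+\varepsilon z),\qquad \mu_h(x)=\kappa\int G(z)m(x,z)\,dz=\frac\kappa\varepsilon\chi(x)\cdot\sigma u(x).$$
Thus $E_h(\chi)=\int\mu_h$. The function $\omega(z)=\int m(x,z)\,dx$ is subadditive. Averaging $\omega(z)\le\omega(z')+\omega(z-z')$ over $|z'|\le1$ gives $\omega\le CE_h$ on the unit ball. Hence
$$\int m(x,z)\,dx\le C(1+|z|)E_h(\chi).\tag{3}$$
In particular, $\|u-\chi\|_{L^1}+\varepsilon\|\nabla u\|_{L^1}\le C\varepsilon E_h(\chi)$.

The *jet* of $\chi$ is $J[\chi]=(u,p)$ with $p=\varepsilon\nabla u$. Explicitly,
$$J[\chi](x)=\int\big(\chi(x+\varepsilon z),\ \chi(x+\varepsilon z)\otimes z\big)\,G(z)\,dz .\tag{4}$$
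It satisfies $|J|+\varepsilon|\nabla J|\le C$.

For $w:\mathbb T\to\mathbb R^P$ with $\sum w_i=0$, assumption (A) and Fourier series give
$$\|w\|_h^2:=-\frac\kappa\varepsilon\int w\cdot\sigma\,G_\varepsilon*w\ \ge\ \frac c\varepsilon\int|J[w]|^2,\tag{5}$$
because $(1+|k|^2)e^{-|k|^2}\le Ce^{-|k|^2/2}$. For any two partitions,
$$E_h(\chi')-E_h(\chi)=\frac{2\kappa}\varepsilon\int(\chi'-\chi)\cdot\sigma u-\|\chi'-\chi\|_h^2 .\tag{6}$$
Consequently
$$\Delta_n:=E_h(\chi^n)-E_h(\chi^{n+1})=\frac{2\kappa}\varepsilon\int(\chi^n-\chi^{n+1})\cdot\sigma u^n+\|\chi^{n+1}-\chi^n\|_h^2 .\tag{7}$$
In both schemes, both terms on the right are nonnegative. So the energy decreases and $\sum\Delta_n\le E_0$.

Differences of partitions satisfy $|\chi'-\chi|\le|\chi'-\chi|^2$. Hence (3), (5) and (7) give
$$\|\chi^{n+k}-\chi^n\|_{L^1}\le C\varepsilon\big(E_0+\|\chi^{n+k}-\chi^n\|_h^2\big)\le C\varepsilon\Big(E_0+k\sum_{l=n}^{n+k-1}\Delta_l\Big).$$
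Split $N$ steps into at most $\lceil\sqrt N\rceil$ blocks of length at most $\lceil\sqrt N\rceil$. This yields
$$\|\chi^{n+N}-\chi^n\|_{L^1}\le CE_0\sqrt{Nh}.\tag{8}$$
Compactness in $BV$ and the theorems of Arzelà–Ascoli and Helly now give the convergent subsequence in Theorem 2. The limit $\chi(t)$ has finite perimeter and is continuous in $t$ with values in $L^1$.

## 3. The two-point function

A *type* is a triple $a=(i,j,\nu)$ with $i<j$ and $\nu\in S^{d-1}$. The types form a compact metric space, a finite disjoint union of spheres. Define $f^a\in\mathbb R^P$ by $f^a_k=\frac12(\sigma_{ik}-\sigma_{jk})$. By (A),
$$f^a_j-f^a_i=\sigma_{ij},\qquad |f^a_k-f^a_l|<\sigma_{kl}\quad\text{if }k\ne l,\ \{k,l\}\ne\{i,j\}.\tag{9}$$
For $x,y\in\mathbb R^d$, define
$$S_a(x,y)=\chi(x)\cdot\sigma\chi(y)-\operatorname{sgn}\big((y-x)\cdot\nu\big)\,f^a\cdot\big(\chi(y)-\chi(x)\big).$$
It vanishes if the two points lie in the same phase. It also vanishes if they lie in phases $i$ and $j$ and the point in phase $j$ is strictly higher in the direction $\nu$. In all other cases $S_a\ge c$.

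The function $s_a(x,z)=\varepsilon^{-1}S_a(x,x+\varepsilon z)$ satisfies
$$0\le s_a\le2m,\qquad s_a(x,2z)\le s_a(x,z)+s_a(x+\varepsilon z,z).\tag{10}$$

Let $\mathcal F_a$ consist of the $P$ constant partitions of $\mathbb R^d$ and of the partitions $\Pi_s$, $s\in\mathbb R$, equal to $e_i$ on $\{z\cdot\nu<s\}$ and to $e_j$ elsewhere. We measure flatness at scale $\varepsilon$ by
$$\beta_a(x)=\inf_{\Pi\in\mathcal F_a}\int G_{\sqrt2}(z)\,|\chi(x+\varepsilon z)-\Pi(z)|\,dz .$$

**Lemma 3.** *For every partition, type and point,*
$$\beta_a(x)^2\le C\iint G_{\sqrt2}(z)G_{\sqrt2}(z')\,S_a(x+\varepsilon z,x+\varepsilon z')\,dz\,dz' .$$

*Proof.* Let $z,z'$ be independent with density $G_{\sqrt2}$. Let $\pi$ be the probability that $S_a(x+\varepsilon z,x+\varepsilon z')\neq0$, and let $\pi_k$ be the probability that $\chi(x+\varepsilon z)=e_k$. It suffices to show $\beta_a\le C\sqrt\pi$.

For $k\notin\{i,j\}$ we have $\pi_k(1-\pi_k)\le\pi$. If one such $\pi_k$ is at least $1/2$, the constant partition $e_k$ gives $\beta_a\le C\pi$. Otherwise all such $\pi_k$ are at most $2\pi$. By continuity, there is $s\in[-\infty,\infty]$ for which the events
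$$\{\chi(x+\varepsilon z)=e_j,\ z\cdot\nu<s\},\qquad\{\chi(x+\varepsilon z)=e_i,\ z\cdot\nu>s\}$$
have the same probability $q$. Since $S_a\ne0$ on their product, $q^2\le\pi$. Comparison with $\Pi_s$, which is constant if $s=\pm\infty$, gives $\beta_a\le C(q+\pi)$. ∎

Let $\mathcal M_a$ be the set of jets (4), taken at $x=0$ and $\varepsilon=1$, of the elements of $\mathcal F_a$. Put $\mathcal M=\bigcup_a\mathcal M_a$. The family $\mathcal F_a$ is translation invariant, and $(1+|z-z_0|)G(z-z_0)\le CG_{\sqrt2}(z)$ for $|z_0|\le1$. Therefore
$$\operatorname{dist}(J[\chi](x),\mathcal M_a)\le C\beta_a(y)\qquad\text{if }|x-y|\le\varepsilon.\tag{11}$$

The next lemma identifies the normal of the new interface. We write $(\sigma p)_k\in\mathbb R^d$ for the $k$-th row of $\sigma p$.

**Lemma 4.** *There is $\delta_0=\delta_0(d,\sigma)\in(0,\frac14\min_{k\neq l}\sigma_{kl})$ with the following property. Let $\delta\le\delta_0$, $a=(i,j,\nu)$ and $\operatorname{dist}((u,p),\mathcal M_a)\le\delta$. Suppose that $k<l$ and that $(\sigma u)_k$ and $(\sigma u)_l$ are both within $\delta$ of the smallest entry of $\sigma u$. Then $(k,l)=(i,j)$ and*
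$$\big|\kappa\big((\sigma p)_k-(\sigma p)_l\big)-\sigma_{ij}\nu\big|\le C\delta\le\sigma_{ij}/2 .$$

*Proof.* At a nearest point of $\mathcal M_a$, the indices $k,l$ are minimal up to $C\delta$. For small $\delta$ this excludes constant partitions. With $N$ the standard normal distribution function and $\theta=N(s)$, the jet of $\Pi_s$ is
$$u'=\theta e_i+(1-\theta)e_j,\qquad p'=N'(s)(e_j-e_i)\otimes\nu .$$
Here $(\sigma u')_i=(1-\theta)\sigma_{ij}$ and $(\sigma u')_j=\theta\sigma_{ij}$. By the strict triangle inequality, all other entries are at least $\min(\theta,1-\theta)\sigma_{ij}+c$. Thus $(k,l)=(i,j)$ and $|s|\le C\delta$. Finally, $(\sigma p')_i-(\sigma p')_j=2\sigma_{ij}N'(s)\nu$ and $2\kappa N'(0)=1$. ∎

Given $B,\phi$ and a time $t$, put $g_a=\sigma_{ij}B\cdot\nu+\phi_i-\phi_j$ and
$$X_h(\chi,t)=\int\inf_a\big(\varepsilon^{-1}\beta_a^2+\mu_h\,g_a^2\big)\,dx,$$
$$W_h(\chi,t)=\kappa\iint G(z)\,(2\operatorname{div}B-z\cdot\nabla B\,z)\,m(x,z)\,dz\,dx .$$
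Using the constant partition $\chi(x)$ in $\beta_a(x)$, and then (3), we get $X_h+|W_h|\le CE_h(\chi)$.

**Proposition 5.** *Fix $t$. Let $\chi_h$ be any partitions with $\chi_h\to\chi$ in $L^1$ and $E_h(\chi_h)\to E(\chi)+\lambda<\infty$. Then $\lambda\ge0$ and*
$$\limsup W_h(\chi_h,t)\le\int(\operatorname{div}B-\mathbf n\cdot\nabla B\,\mathbf n)\,d\mu+C\lambda,$$
$$\limsup X_h(\chi_h,t)\le\int g^2\,d\mu+C\lambda .$$

*Proof.* Set $a(x)=(i,j,\mathbf n(x))$ on $I_{ij}$, and fix $\theta>0$. There is a smooth partition of unity $(\zeta_a)$, indexed by finitely many types, such that
$$\sum_a\int\zeta_a(x)\operatorname{dist}(a,a(x))\,d\mu\le\theta .\tag{12}$$
Indeed, choose disjoint compact sets which carry almost all of $\mu$ and on which $a(x)$ is almost constant. Let $\zeta_a=1$ on the corresponding set.

Let $q_a(x,z)$ be smooth in $x$ and Lipschitz in $a$, with bounds of order $1+|z|^2$. We have
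$$m-s_a=\operatorname{sgn}(z\cdot\nu)\,\varepsilon^{-1}f^a\cdot\big(\chi_h(x+\varepsilon z)-\chi_h(x)\big).$$
Moving the difference quotient onto the test function shows that
$$\iint G\,\zeta_aq_a\,(m-s_a)\to\sum_{k<l}\int_{I_{kl}}\int G\,\zeta_aq_a\operatorname{sgn}(z\cdot\nu)\,(z\cdot\mathbf n)(f^a_l-f^a_k)\,dz\,d\mathcal H^{d-1}.$$
Apart from the factor $\zeta_a$, the inner integral is Lipschitz in $a$. So (12) and (9) give
$$\lim_{h\to0}\sum_a\kappa\iint G\,\zeta_aq_a\,(m-s_a)=\kappa\iint G\,q_{a(x)}\,|z\cdot\mathbf n|\,dz\,d\mu+O(\theta),\tag{13}$$
where the implied constant does not depend on $(\zeta_a)$. We will use the Gaussian moments
$$\kappa\int G\,|z\cdot\mathbf n|\,dz=1,\qquad\kappa\int G\,|z\cdot\mathbf n|\,z\otimes z\,dz=\mathrm{Id}+\mathbf n\otimes\mathbf n .$$

Taking $q=1$ in (13) gives
$$\lim_{h\to0}\sum_a\kappa\iint G\,\zeta_as_a=\lambda+O(\theta).$$
Since $s_a\geq0$ and $\theta$ is arbitrary, $\lambda\ge0$.

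By (3) and (10), shifting the argument of $\zeta_a$ by $\varepsilon$ times a Gaussian variable changes integrals of this kind by $o(1)$. The doubling inequality in (10) therefore gives
$$\limsup_{h\to0}\sum_a\iint G_2\,\zeta_as_a\le C\lambda+O(\theta).\tag{14}$$
Since $(1+|z|^2)G\le CG_2$, this controls the $s_a$-term in (13).

The choice $q=2\operatorname{div}B-z\cdot\nabla Bz$ now gives the bound for $W_h$, up to $O(\theta)$. The choice $q_a=g_a^2$ gives
$$\limsup\sum_a\int\zeta_a\,\mu_h\,g_a^2\le\int g^2d\mu+C\lambda+O(\theta).$$
Lemma 3, the identity $G_{\sqrt2}*G_{\sqrt2}=G_2$ and (14) give
$$\limsup\sum_a\int\zeta_a\,\varepsilon^{-1}\beta_a^2\le C\lambda+O(\theta).$$
Bound the infimum in $X_h$ by the average with weights $\zeta_a$, and let $\theta\to0$. ∎

## 4. The one-step inequality

Fix $\delta=\delta_0/4$. Choose a Lipschitz function $\eta$ of the jet, with values in $[0,1]$, such that $\eta=0$ if $\operatorname{dist}(J,\mathcal M)\le2\delta$ and $\eta=1$ if $\operatorname{dist}(J,\mathcal M)\ge3\delta$. For $J=(u,p)$, define the $\mathbb R^P$-valued functions
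$$r(x,t,J)=-\kappa\,\sigma pB(x,t)-\phi(x,t),\qquad\rho(x,t,J)=\eta(J)\,r(x,t,J).$$
On the bounded set of possible jets, both are bounded by $C$ and are $C$-Lipschitz in $J$. Put
$$K(\chi,t)=\int\chi\cdot\rho(x,t,J[\chi])\,dx,\qquad F(\chi,t)=E_h(\chi)-\int\chi\cdot\phi(\cdot,t)-K(\chi,t).$$
By (11), the *rough set* $Z(\chi)=\{x:\operatorname{dist}(J[\chi](x),\mathcal M)\ge\delta\}$ satisfies
$$|Z(\chi)|\le C\varepsilon X_h(\chi,t)\le C\varepsilon E_h(\chi).\tag{15}$$
In particular, $K=O(\varepsilon)$ along the scheme.

**Proposition 6.** *Let $t=nh\le T-h$, $\chi=\chi^n$, $\chi^+=\chi^{n+1}$, $b=b^n$ and $\Lambda^n=2\kappa b/\varepsilon$. If $|b|\le\delta$, then*
$$\begin{aligned}\frac{F(\chi^+,t+h)-F(\chi,t)}h\le{}&W_h(\chi,t)-L(\chi,t)+CX_h(\chi,t)+CX_h(\chi^+,t+h)\\&+\Lambda^n\cdot\int\chi\operatorname{div}B+O(\varepsilon+|b|^2).\end{aligned}$$

*Proof.* Test functions are evaluated at time $t$ unless stated otherwise. Let
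$$\Phi=\mathrm{id}+hB,\qquad\tilde\chi=\chi\circ\Phi^{-1},\qquad w=\chi^+-\tilde\chi .$$
Write $J=(u,p)$, $\tilde J=(\tilde u,\tilde p)$ and $J^+$ for the jets of $\chi$, $\tilde\chi$ and $\chi^+$.

**Step 1: transport.** Put $z'=(\Phi(x+\varepsilon z)-\Phi(x))/\varepsilon$. Then $|z'-z|\le Ch|z|$ and $z'=z+h\nabla B(x)z+O(h\varepsilon|z|^2)$. A change of variables in (4) gives
$$\tilde J(\Phi(x))=\int\big(\chi(x+\varepsilon z),\ \chi(x+\varepsilon z)\otimes z'\big)\,G(z')\det\nabla\Phi(x+\varepsilon z)\,dz .$$
This proves the first of the following bounds. The other two follow by Taylor expansion, using $\varepsilon^2=2h$:
$$|\tilde J\circ\Phi-J|\le Ch,\qquad|\tilde J-J|\le C\varepsilon,\qquad\Big|\frac2\varepsilon(\tilde u-u)+pB\Big|\le C\varepsilon.\tag{16}$$
Similarly, using (3) for the remainder,
$$\begin{aligned}E_h(\tilde\chi)&=\kappa\iint G(z')\det\nabla\Phi(x)\det\nabla\Phi(x+\varepsilon z)\,m(x,z)\,dz\,dx\\&=E_h(\chi)+hW_h(\chi,t)+O(h\varepsilon).\end{aligned}$$

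By (16), both $\eta(\tilde J)$ and $\eta(\tilde J\circ\Phi)$ vanish outside $Z(\chi)$. A change of variables therefore gives
$$K(\tilde\chi,t)-K(\chi,t)=O(h)|Z(\chi)|=O(h\varepsilon).$$
Also $K(\chi^+,t+h)-K(\chi^+,t)=O(h\varepsilon)$ by (15), and $\|\chi^+-\chi\|_{L^1}=O(\varepsilon)$ by (8). Expanding the terms with $\phi$, we obtain
$$F(\chi^+,t+h)-F(\chi,t)=F(\chi^+,t)-F(\tilde\chi,t)+h(W_h-L)(\chi,t)+O(h\varepsilon).\tag{17}$$

Now apply (6) to $\chi^+$ and $\tilde\chi$, and use the last bound in (16). For some $r'$ with $|r'|\le C\varepsilon$,
$$E_h(\chi^+)-E_h(\tilde\chi)-\int w\cdot\phi=-\|w\|_h^2+\int w\cdot\rho(J)+\int\Theta-\Lambda^n\cdot\int w,\tag{18}$$
where
$$\Theta=w\cdot\Big(\frac{2\kappa}\varepsilon(\sigma u+b)+(1-\eta(J))\,r(J)+r'\Big).$$
If $b\ne0$, then $\int\chi^+=\int\chi$. So in both schemes
$$-\Lambda^n\cdot\int w=h\Lambda^n\cdot\int\chi\operatorname{div}B+O(h\varepsilon).\tag{19}$$

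**Step 2: the rough region.** We have the identity
$$\int w\cdot\rho(J)=K(\chi^+,t)-K(\tilde\chi,t)+\int w\cdot\big(\rho(J)-\rho(\tilde J)\big)+\int\chi^+\cdot\big(\rho(\tilde J)-\rho(J^+)\big).$$
Both integrands on the right vanish outside $Z=Z(\chi)\cup Z(\chi^+)$. The first is at most $C\varepsilon$, and the second is at most $C|J[w]|$. By Young's inequality and (5),
$$\int w\cdot\rho(J)\le K(\chi^+,t)-K(\tilde\chi,t)+\|w\|_h^2+C\varepsilon|Z| .\tag{20}$$

**Step 3: the flat region.** We claim that
$$\int\Theta\le ChX_h(\chi,t)+h\,O(\varepsilon^2+|b|^2).\tag{21}$$
The thresholding rule gives $w\cdot(\sigma u+b)\le0$ pointwise. On $\{\eta(J)=1\}\subset Z(\chi)$ we thus have $\Theta\le C\varepsilon$, and (15) bounds this contribution. It remains to consider, for each $k<l$, the set
$$A=\big\{\eta(J)<1,\ \ \{\chi^+,\tilde\chi\}=\{e_k,e_l\},\ \ \Theta>0\big\}.$$

Put $\psi=(\sigma u+b)_k-(\sigma u+b)_l$. On $A$,
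$$0<\Theta\le|r_k-r_l|+C\varepsilon-\frac{2\kappa}\varepsilon|\psi| .\tag{22}$$
Hence $|\psi|\le C\varepsilon$ on $A$. One of the indices $k,l$ minimizes $\sigma u+b$, so both minimize $\sigma u$ up to $C\varepsilon+2|b|\le\delta_0$. Since $\operatorname{dist}(J,\mathcal M)<3\delta$, Lemma 4 gives $|\nabla\psi|\ge c/\varepsilon$ on $A$. Moreover, $(\sigma u)_k+(\sigma u)_l\ge\sigma_{kl}$ by the triangle inequality. So on $A$ every entry of $\sigma u$ is at least $\sigma_{kl}/4$.

Tile $\mathbb T$ by cubes with side between $c_1\varepsilon/2$ and $c_1\varepsilon$, where $c_1=c_1(d,\sigma)$ is small. Since $\varepsilon|\nabla J|\le C$, every cube $Q$ meeting $A$ has two properties:

- $\partial_v\psi\ge c/\varepsilon$ throughout $Q$, for some fixed unit vector $v$;
- $\varepsilon\mu_h\ge c$ throughout $Q$.

Let $R_Q=\sup_{Q\cap A}|r_k-r_l|+C\varepsilon$. Integrating (22) along lines parallel to $v$ gives
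$$\int_{Q\cap A}\Theta\le\int_Q\Big(R_Q-\frac{2\kappa}\varepsilon|\psi|\Big)_+\le C\varepsilon^{d+1}R_Q^2\le C\varepsilon|Q|R_Q^2 .\tag{23}$$

For $x\in Q\cap A$, every $y\in Q$ and *every* type $a$, we have
$$|r_k-r_l|(x)\le|g_a(x)|+C\big(\beta_a(y)+|b|+\varepsilon\big).$$
If the bracket is small, this follows from (11) and Lemma 4. Otherwise it follows from $|r|\le C$. Since $g_a(x)=g_a(y)+O(\varepsilon)$ and $\varepsilon\mu_h(y)\ge c$, we conclude that
$$R_Q^2\le C\inf_a\big(\beta_a^2+\varepsilon\mu_hg_a^2\big)(y)+\varepsilon\mu_h(y)\,O(\varepsilon^2+|b|^2)\qquad\text{for all }y\in Q.$$
Integrate this over $y\in Q$, insert it in (23), and sum over the cubes. This proves (21).

Finally, combine (17)–(21). The terms $\|w\|_h^2$ cancel, and (15) bounds $\varepsilon|Z|$ by $Ch\big(X_h(\chi,t)+X_h(\chi^+,t+h)\big)$. ∎

## 5. Proof of Theorem 2

Take the subsequence from §2. Proposition 5 gives $\lambda\ge0$.

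**The multipliers.** In the volume-preserving case we first show that
$$\sum_{nh\le T}h|\Lambda^n|^2=2\kappa^2\sum_{nh\le T}|b^n|^2\quad\text{is bounded as }h\to0.\tag{24}$$
Constants in this argument may depend on the limit $\chi$.

All phases of $\chi(t)$ have positive volume. So $v\cdot\chi(t)$ is nonconstant for each unit vector $v$ with $\sum v_k=0$. By compactness in $(v,t)$ and uniform convergence, there is a finite family of smooth vector fields with the following property: for small $h$ and $nh\le T$, some member $U$ satisfies
$$\Lambda^n\cdot\int\chi^n\operatorname{div}U\le-|\Lambda^n| .$$

Let $\chi_s=\chi^n\circ(\mathrm{id}+sU)^{-1}$ for $0<s\le\varepsilon$. The thresholding rule gives $\int(\chi_s-\chi^{n+1})\cdot(\sigma u^n+b^n)\ge0$. With (7) and volume preservation, this implies
$$\begin{aligned}\frac s2|\Lambda^n|&\le\Delta_n+\frac{2\kappa}\varepsilon\int(\chi_s-\chi^n)\cdot\sigma u^n\\&=\Delta_n+2\kappa\iint\Big(G\big(z-\tfrac s\varepsilon U\big)\det(\mathrm{Id}+s\nabla U)-G(z)\Big)m\\&=\Delta_n+\frac{2\kappa s}\varepsilon\iint G(z)\,z\cdot U(x)\,m+O(s+s^2/h).\end{aligned}$$
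By the symmetry $(x,z)\mapsto(x+\varepsilon z,-z)$, the last integral equals
$$\frac12\iint G\,z\cdot\big(U(x)-U(x+\varepsilon z)\big)\,m=O(\varepsilon).$$
The choice $s=\varepsilon\sqrt{(\Delta_n+h)/(E_0+1)}$ gives $h|\Lambda^n|^2=O(\Delta_n+h)$. This proves (24). After passing to a further subsequence, $\Lambda^{\lfloor t/h\rfloor}\rightharpoonup\Lambda$ in $L^2$.

**Summation.** Sum Proposition 6, multiplied by $h$, over $n<\lfloor\tau/h\rfloor$. By (24), only boundedly many steps have $|b^n|>\delta$. In each of them $F$ increases by at most $O(\varepsilon)$, by (7), (8) and (15). The right side of the proposition, multiplied by $h$, is also $O(\varepsilon)$ in these steps. They therefore do not affect the limit.

The accumulated error $\sum h\,O(\varepsilon+|b^n|^2)$ tends to zero, and so does $K$. Replacing $nh$ by $t\in[nh,(n+1)h)$ in the test functions changes $W_h$ and $X_h$ by $O(h)$. Both are uniformly bounded. Proposition 5 at each time and the reverse Fatou lemma now give (2). ∎

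## 6. Proof of Theorem 1

From now on, constants may depend on $\bar\chi$. Let $d_{ij}=\min\{1,\operatorname{dist}(\cdot,\bar I_{ij}(t))\}$, with $d_{ij}=1$ if the interface is empty. Write $D_t=\partial_t+B\cdot\nabla$. The following proposition is proved in §7.

**Proposition 7.** *Assume (S) and let $\bar\chi$ be a regular flow. There are a smooth vector field $B$, whose flow transports the phases $\bar\Omega_i$, and fields $\xi_i\in C^1(\mathbb T\times[0,T];\mathbb R^d)$ such that $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$ satisfies:*

- **(C1)** *$\xi_{ij}=\bar{\mathbf n}_{ij}$ on $\bar I_{ij}$, and $|\xi_{ij}|\le1-c\,d_{ij}^2$;*
- **(C2)** *$|\xi_{ij}\cdot D_t\xi_{ij}|\le Cd_{ij}^2$;*
- **(C3)** *$|D_t\xi_{ij}+\nabla B^{\mathsf T}\xi_{ij}-\gamma_{ij}\xi_{ij}|\le Cd_{ij}$ for a bounded function $\gamma_{ij}$;*
- **(C4)** *$|\sigma_{ij}(B\cdot\xi_{ij}+\operatorname{div}\xi_{ij})-\alpha_i+\alpha_j|\le Cd_{ij}$;*
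- **(C5)** *$\operatorname{div}B=0$ on all interfaces.*

Let $\vartheta_i$ be the signed distance to $\partial\bar\Omega_i(t)$, negative inside. If this boundary is empty, use the constant $\pm1$ of the appropriate sign. These functions are Lipschitz in $(x,t)$. The flow of $B$ over a time $s$ distorts distances by a factor of at most $e^{Cs}$. Together with (C5), this gives
$$|D_t\vartheta_i|+|\operatorname{div}B|\le C|\vartheta_i|\ \text{ a.e.},\qquad|\vartheta_i|+|\vartheta_j|\le Cd_{ij}.\tag{25}$$

Let $(\chi,E_*)$ be any limit from Theorem 2. On its interface $I_{ij}$, write $\xi=\xi_{ij}$ and $\mathsf d=d_{ij}$. Define
$$\mathcal E=E_*-\sum_i\int\chi_i\operatorname{div}\xi_i=\lambda+\int(1-\mathbf n\cdot\xi)\,d\mu,$$
$$\mathcal V=\int(\chi-\bar\chi)\cdot\vartheta=\sum_i\int|\chi_i-\bar\chi_i|\,|\vartheta_i| .$$
Both are bounded and nonnegative, and both vanish at $t=0$. By (C1),
$$|\mathbf n-\xi|^2+\mathsf d^2+|(\mathbf n-\xi)\cdot\xi|\le C(1-\mathbf n\cdot\xi).\tag{26}$$

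We use (2) with $\phi_i=\operatorname{div}\xi_i-\vartheta_i-\alpha_i$, first for smooth approximations of $\xi_i$ and $\vartheta_i$. For smooth fields,
$$\partial_t\operatorname{div}\xi_i+\operatorname{div}(B\operatorname{div}\xi_i)=\operatorname{div}\big(D_t\xi_i+\xi_i\operatorname{div}B-\nabla B\,\xi_i\big).$$
After applying the divergence theorem to this term, the inequality involves only first derivatives of $\xi_i$. Derivatives of $\vartheta_i$ occur only in volume integrals. The constant in (2) stays bounded along the approximation, so we may pass to the limit.

Next we subtract the transport identity
$$\frac d{dt}\int\bar\chi\cdot(\vartheta+\alpha)=\int\bar\chi\cdot(D_t+\operatorname{div}B)(\vartheta+\alpha).$$
In the volume-preserving case, $\int(\chi-\bar\chi)=0$ and $\int\bar\chi\operatorname{div}B=0$. In the free case, $\alpha=\Lambda=0$. In both cases we obtain
$$\begin{aligned}(\mathcal E+\mathcal V)(\tau)\le\int_0^\tau\Big\{&\int(\mathcal R+Cg^2)\,d\mu+C\lambda\\&+\int(\chi-\bar\chi)\cdot\big(D_t\vartheta+(\vartheta+\alpha+\Lambda)\operatorname{div}B\big)\Big\}dt,\end{aligned}$$
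where
$$\begin{aligned}\mathcal R&=(1-\mathbf n\cdot\xi)\operatorname{div}B-\mathbf n\cdot\nabla B(\mathbf n-\xi)-\mathbf n\cdot D_t\xi\\&=(1-\mathbf n\cdot\xi)\operatorname{div}B-(\mathbf n-\xi)\cdot\nabla B(\mathbf n-\xi)-(\mathbf n-\xi)\cdot(D_t\xi+\nabla B^{\mathsf T}\xi)-\xi\cdot D_t\xi .\end{aligned}$$

By (C2), (C3) and (26), $\mathcal R\le C(1-\mathbf n\cdot\xi)$. By (C4) and (25), $|g|\le C(|\mathbf n-\xi|+\mathsf d)$, so $g^2$ obeys the same bound. By (25), the volume integral is at most $C(1+|\Lambda|)\mathcal V$. Thus
$$(\mathcal E+\mathcal V)(\tau)\le C\int_0^\tau(1+|\Lambda|)(\mathcal E+\mathcal V)\,dt .$$
Gronwall's lemma gives $\mathcal E=\mathcal V=0$. Hence $\chi=\bar\chi$ and $E_*=E(\bar\chi)$ on $[0,T]$.

The limit does not depend on the subsequence, so the whole family converges. The energies are monotone in $t$ and their limit is continuous, so they converge uniformly. ∎

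## 7. Proof of Proposition 7

Let $\Gamma$ be the set of triple junctions. We use the charts from the definition of a regular flow, transported by $\Psi_t$. In these coordinates $y$ the partition does not depend on time. Near $\Gamma$ we write $y=(y',y'')\in\mathbb R^2\times\mathbb R^{d-2}$.

**Step 1: the velocity.** Start with the velocity field of $\Psi_t$. We may add to it any smooth field tangent to the interfaces and to $\Gamma$. To obtain (C5), it therefore suffices to solve $\operatorname{div}U=f$ on the interfaces, for a given smooth $f$, with such a field $U$.

By linearity, assume that $f$ is supported in one chart. Absorbing the volume density into $U$ and $f$, we may use the coordinate divergence. In a two-phase chart with interface $\{y_1=0\}$, take $U=fy_1e_1$. In a junction chart, take
$$U=\zeta(y')\Big(\int_0^1sf(sy',y'')\,ds\Big)(y',0),$$
where the cutoff $\zeta$ equals $1$ near $0$. Then $f-\operatorname{div}U$ vanishes near $\Gamma$, which reduces the problem to the two-phase case.

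This defines $B$. From now on $\Psi_t$ denotes its flow.

**Step 2: reduction to (C1).** Let $\mathcal C$ be the algebra of functions $v$ for which $t\mapsto v(\Psi_t(\cdot),t)$ is $C^1$ with values in $W^{2,\infty}$. Suppose that fields $\xi_i\in\mathcal C$ satisfy (C1). We check (C2)–(C4).

The nonnegative function $v=1-|\xi_{ij}|^2$ vanishes on $\bar I_{ij}$ together with its gradient. The interface is fixed in the transported coordinates, so the same is true of $D_tv\in W^{2,\infty}$. This gives (C2).

Let $\tau$ be a tangent vector to $\bar I_{ij}$ transported by the flow. Differentiating $\xi_{ij}\cdot\tau=0$ in time shows that $R=D_t\xi_{ij}+\nabla B^{\mathsf T}\xi_{ij}$ is normal on $\bar I_{ij}$. So the Lipschitz field $R-(R\cdot\xi_{ij})\xi_{ij}$ vanishes there, which gives (C3).

Finally, $\nabla v=0$ implies $\operatorname{div}\xi_{ij}=H_{ij}$ on $\bar I_{ij}$. By the motion law, the Lipschitz function in (C4) vanishes there.

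Condition (C1) is preserved by convex combinations. By a transported partition of unity, it suffices to construct $\xi_i\in\mathcal C$ satisfying (C1) in a small transported neighborhood of each point.

**Step 3: away from junctions.** Inside a phase, take all $\xi_k=0$. Near an interior point of $\bar I_{ij}$, $i<j$, let $s$ be the signed distance with $\nabla s=\bar{\mathbf n}_{ij}$ on the interface. Take
$$\xi_k=-\tfrac12(\sigma_{ik}-\sigma_{jk})(1-s^2)\nabla s .$$
Then (9) gives (C1).

**Step 4: the three phases at a junction.** Call them $1,2,3$, and let $\iota,\iota'$ range over the pairs $12,23,31$. In the chart, $\bar I_\iota=\{y'\in L_\iota\}$ for a ray $L_\iota$. Extend this hypersurface across $\Gamma$, and let $s_\iota$ be the signed distance to the extension, with $\nabla s_\iota=\bar{\mathbf n}_\iota$ on $\bar I_\iota$.

On $\Gamma$, consider the symmetric matrix $M=\sum\sigma_\iota\nabla^2s_\iota$. Differentiating Herring's condition shows that $M$ annihilates the tangent space of $\Gamma$. The motion law and Herring's condition give
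$$\operatorname{tr}M=\sum\sigma_\iota H_\iota=-B\cdot\sum\sigma_\iota\bar{\mathbf n}_\iota=0 .$$
Thus $M$ is a traceless map of the normal plane of $\Gamma$.

The three normals are pairwise nonparallel, so the maps $\bar{\mathbf n}_\iota\otimes\bar{\mathbf n}_\iota$ form a basis of the symmetric maps of this plane. Composing with the rotation by $90^\circ$, we see that the maps $\bar{\mathbf n}_\iota^\perp\otimes\bar{\mathbf n}_\iota$ form a basis of the traceless maps. Hence there are smooth fields $v_\iota\perp\bar{\mathbf n}_\iota$ on $\Gamma$ with
$$M+\sum\sigma_\iota v_\iota\otimes\bar{\mathbf n}_\iota=0 .$$
Extend them smoothly and set
$$N_\iota=\frac{\nabla s_\iota+s_\iota v_\iota}{|\nabla s_\iota+s_\iota v_\iota|},\qquad q_\iota=\operatorname{dist}^2(y',L_\iota),\qquad\Xi=\sum\sigma_\iota(1-q_\iota)N_\iota .$$
Here $q_\iota\in\mathcal C$ and $q_\iota\ge c\,d_\iota^2$. On $\Gamma$ we have $\nabla N_\iota=\nabla^2s_\iota+v_\iota\otimes\bar{\mathbf n}_\iota$. Therefore $\Xi\in\mathcal C$ vanishes on $\Gamma$ together with its gradient.

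Choose a partition of unity $\omega_\iota(y')$ which is $0$-homogeneous and smooth away from $0$, with $\omega_\iota=1$ in a conical neighborhood of $L_\iota$. Since $|\nabla^k\omega_\iota|\le C|y'|^{-k}$, we have $\omega_\iota\Xi\in\mathcal C$.

The orthogonal complements of any two of the $N_\iota$ together span $\mathbb R^d$. So, using linear maps with smooth coefficients, we can split
$$\omega_{\iota'}\Xi=\sum_{\iota\ne\iota'}\Xi_{\iota'\iota},\qquad\Xi_{\iota'\iota}\perp N_\iota .$$
Define
$$\xi_\iota=(1-q_\iota)N_\iota-\sigma_\iota^{-1}\sum_{\iota'\ne\iota}\Xi_{\iota'\iota}.$$
Then $\sum\sigma_\iota\xi_\iota=0$. Hence there are $\xi_1,\xi_2,\xi_3\in\mathcal C$ with $\xi_i-\xi_j=\sigma_{ij}\xi_{ij}$.

The correction term in $\xi_\iota$ is $O(|y'|^2)$ and vanishes in a cone around $L_\iota$, so it is $O(q_\iota)$. It is also orthogonal to $N_\iota$. Thus $\xi_\iota=\bar{\mathbf n}_\iota$ on $\bar I_\iota$, and near $\Gamma$
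$$|\xi_\iota|^2=(1-q_\iota)^2+O(q_\iota^2)\le1-q_\iota .$$
This is (C1) for these three pairs.

**Step 5: the other phases at a junction.** Let $\pi$ be the orthogonal projection onto the affine plane through $\mathsf v_1,\mathsf v_2,\mathsf v_3$. Let $\mathcal A(x,t)$ be the affine map on this plane which sends $\mathsf v_i$ to $\xi_i(x,t)$ for $i=1,2,3$. Put $\xi_k=\mathcal A(\pi\mathsf v_k)$ for every $k$.

On $\Gamma$ the map $\mathcal A$ is an isometry. If $k\ne l$ and $\{k,l\}\not\subset\{1,2,3\}$, affine independence gives $|\pi\mathsf v_k-\pi\mathsf v_l|<\sigma_{kl}$. By continuity, $|\xi_{kl}|\le1-c$ in a small neighborhood of the junction point, uniformly on $[0,T]$. The interface $\bar I_{kl}$ does not meet this neighborhood, so (C1) holds for all pairs. ∎
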